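\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{\Omega}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
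\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[Reducing an equation to one parameter]{The least degree of a branched cover reducing an equation to one parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that the generic equation with Galois group $G$, in characteristic $0$, can be reduced to one parameter by adjoining a root of a polynomial of degree $n$. We prove that $G$ has a cyclic subgroup of index at most $n^{1+o(1)}$. No hypothesis on $G$ is needed, the exponent is optimal, and the corresponding linear bound is false. For the general complex polynomial of large degree $m$ we find the least $n$ exactly: it is $m!$ divided by the largest order of a permutation of $m$ letters. We also find it for $\PSL_2(\F_p)$ when $p$ is large.
\end{abstract}
\maketitle

\section{Introduction}

Fix a finite group $G$ and a field $k$ of characteristic $0$. A $G$-torsor over a field $K\supset k$ can be thought of as an equation with Galois group contained in $G$. Its \emph{essential dimension} \cite{BR} is the least transcendence degree over $k$ of a subfield over which it is defined. Enlarging $K$ can lower this number. Following Farb and Wolfson \cite{FW}, who trace the question to Hamilton, we ask how large an extension is needed to lower it to $1$.

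\begin{definition}[{\bf The one-parameter degree}]\label{d:nu}
Let $\ed_k(G;\le n)$ be the least $j$ such that every $G$-torsor over every field containing $k$ has essential dimension at most $j$ over some extension of degree at most $n$. Put
\[
\nu_k(G):=\min\{n:\ed_k(G;\le n)\le 1\},\qquad \nu(G):=\nu_{\Cb}(G).
\]
\end{definition}

Geometrically, the extension is a $G$-equivariant branched cover of degree at most $n$.\footnote{We allow this cover to be reducible, as in \cite{Sh}. Our lower bounds hold a fortiori if only irreducible covers are allowed.} Let $e(G)$ be the largest order of an element of $G$. Then $c(G):=|G|/e(G)$ is the least index of a cyclic subgroup.

\begin{example}[{\bf Cyclic subgroups}]\label{ex:cyc}
An extension of degree at most $c(G)$ makes the Galois group cyclic. Over $\Cb$ the equation then takes the form $x^r=a$, which has one parameter. Hence $\nu(G)\le c(G)$.
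\end{example}

This reduction never leaves the splitting field. Accessory irrationalities can do better: Klein's solution of the quintic gives $\nu(A_5)=2$, whereas $c(A_5)=12$.

\begin{problem}
How much smaller than $c(G)$ can $\nu(G)$ be? What is $\nu(S_m)$?
\end{problem}

\para{Results}
Our first theorem shows that $\nu(G)=c(G)^{1-o(1)}$, uniformly over all finite groups.

\begin{theorem}[{\bf Main Theorem}]\label{t:main}\mbox{}
\begin{enumerate}
\item For every $\eps>0$ there is a constant $C_\eps$ with the following property. Let $k$ be a field of characteristic $0$, let $n\ge1$, and let $G$ be a finite group with no cyclic subgroup of index at most $C_\eps n^{1+\eps}$. Then $\ed_k(G;\le n)>1$.
\item This is false for $\eps=0$. There are groups $G$ and integers $n\to\infty$ with $\ed_{\Cb}(G;\le n)=1$ and $c(G)\sim n\log n/\log\log n$.
\end{enumerate}
\end{theorem}

For two classical families we remove the error altogether. Let $L(m):=e(S_m)$ be Landau's function. Theorems of Landau and Nicolas (see \cite[\S1.1]{Ni}) give
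\begin{equation}\label{e:landau}
\log L(m)\sim\sqrt{m\log m},\qquad L(m+1)/L(m)\to1 .
\end{equation}

\begin{theorem}[{\bf Exact values}]\label{t:exact}\mbox{}
\begin{enumerate}
\item For all sufficiently large $m$,
\[
\nu(S_m)=\frac{m!}{L(m)}\qquad\text{and}\qquad \frac{m!}{2L(m)}\le\nu(A_m)\le\frac{m!}{2L(m-2)}.
\]
In particular $\nu(A_m)\sim m!/(2L(m))$.
\item For all sufficiently large primes $p$,
\[
\nu(\PSL_2(\F_p))=\begin{cases}(p^2-1)/4&\text{if }p\equiv1\pmod4,\\ (p^2-1)/2&\text{if }p\equiv3\pmod4.\end{cases}
\]
\end{enumerate}
\end{theorem}

\begin{remarks}\mbox{}
\begin{enumerate}
\item By Theorem~\ref{t:exact}(1), no accessory equation improves on Example~\ref{ex:cyc} for the general polynomial of large degree.
\item The lower bounds in Theorem~\ref{t:exact} hold over every field of characteristic $0$. Theorem~\ref{t:main}(1) needs a restriction on the characteristic, since $\mathrm{SL}_2(\F_{2^a})$ has essential dimension $1$ over $\overline{\F}_2$.
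\item We obtain no explicit value for $C_\eps$ or for the thresholds in Theorem~\ref{t:exact}. The classification of finite simple groups enters only through the results quoted in Section~\ref{s:perm}, and only Theorem~\ref{t:exact}(1) depends on it.
\end{enumerate}
\end{remarks}

\begin{remark}[{\bf Previous methods}]
Farb and Wolfson \cite[Theorem 1.6]{FW} prove $\ed_k(G;\le n)>1$, over any perfect field, under three hypotheses: $G$ has no proper subgroup of index at most $n$; some subgroup of order greater than $n$ acts faithfully on $\Pb^1$; and $G$ acts nontrivially on no curve of genus at most $(n-1)^2$. The first hypothesis confines their theorem to $n<m$ for $A_m$ and to $n\le p$ for $\PSL_2(\F_p)$.

Shukla \cite{Sh} proves that $\nu(S_5)=4$, that $6\mid\nu(S_m)$ for $m\ge6$, and that $\nu(G)\ge c(A)$ for every abelian subgroup $A\le G$. The last bound settles the case of abelian $G$. For $S_m$ it is only exponential in $m$.
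\end{remark}

The proofs go as follows. A reduction to one parameter yields a curve $C$ in the projective space of a representation of a subgroup $H\le G$. The Fubini--Study area of $C/H$ is at most $n/|G|$. The structure theory of approximate groups \cite{BGT} shows that near each point of $C$ the action is governed by an almost nilpotent group. This gives an isoperimetric inequality on $C/H$, and so a lower bound for its area. For $S_m$ we go further, and write the area as a sum of rational numbers each of which is $0$ or at least $1/L(m)$.

We write $X\ll Y$ for $X=O(Y)$.

\section{Curves in projective space}

A \emph{linear $H$-curve of degree $d$} is a nonconstant $H$-equivariant map $f\colon C\to\Pb(W)$ with $\deg f^*\mathcal O(1)=d$. Here $C$ is a smooth connected projective complex curve with a faithful action of $H$, and $\Pb(W)$ is the space of lines in a representation $W$ of $H$, not necessarily faithful.

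The following translation combines two known ideas: twisting, as in \cite{DR}, and the constancy of the class of a rational family of divisors, used in \cite{Sh} for $S_5$.

\begin{proposition}\label{p:crit}
The number $\nu(G)$ is the minimum of $[G:H]\,d$ over all subgroups $H\le G$ and all linear $H$-curves, where $d$ is the degree. Moreover $\nu_k(G)\ge\nu(G)$ for every field $k$ of characteristic $0$.
\end{proposition}

\begin{proof}
Let $f$ be a linear $H$-curve of degree $d$. After an extension of degree at most $[G:H]$, any $G$-torsor is induced from an $H$-torsor $T$. The twist of $\Pb(W)$ by $T$ is a projective space, by Hilbert's Theorem 90. A general hyperplane therefore gives a point of degree at most $d$ on the twist of the free locus of $C$. Over the residue field of this point, $T$ is a fiber of $C\to C/H$. So $\nu(G)\le[G:H]d$.

Conversely, let $V$ be the regular representation and $F=\Cb(V)$. Suppose that $[K:F^G]\le n$, and that over $K$ the torsor $F/F^G$ descends to a subfield $K_0$ of transcendence degree at most $1$. We may take $K_0$ algebraically closed in $K$. Let $H=\Gal(FK/K)\le G$, so that $[FK:F]\le n/[G:H]$. If $H=1$, take $C=\Pb^1$ and $d=1$.

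Suppose $H\ne1$. The absolute Galois group of $K$ surjects onto that of $K_0$. Hence $FK$ contains a finite Galois extension $\Cb(C)$ of $K_0$ on which $H$ acts faithfully. The inclusions of $F$ and $\Cb(C)$ in $FK$ define an irreducible $H$-invariant divisor $Z\subset V\times C$. It dominates both factors, and has degree $d\le[FK:F]$ over $V$. The restriction $\mathcal L$ of $\mathcal O(Z)$ to $\{0\}\times C$ is an $H$-linearized line bundle of degree $d$. Since $\Pic(V\times C)=\Pic(C)$, the general fibers $Z_v$ belong to $|\mathcal L|$. They have no common point, because $Z$ is irreducible and dominates $C$. Thus $C\to\Pb(H^0(C,\mathcal L)^*)$ is a linear $H$-curve of degree $d$.

Finally, a reduction of $k(V)/k(V)^G$ to one parameter is defined over a finitely generated subfield of $k$. Embed this subfield in $\Cb$, extend scalars, and pass to a component of the accessory extension. The preceding argument then gives $\nu(G)\le\nu_k(G)$.
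\end{proof}

\begin{remark}
If $G\ne1$ has no proper subgroup of index at most $n$ and $\nu(G)\le n$, it follows that $G$ acts nontrivially on a curve $f(C)$ of geometric genus at most $\binom{n-1}{2}$. This recovers \cite[Theorem 1.6]{FW} in characteristic $0$. It also gives $\ed_{\Cb}(\PSL_2(\F_7);\le3)>1$, a case left open there.
\end{remark}

\section{Groups that almost fix a point}

From now on all representations are unitary. We give $\Pb(W)$ the Fubini--Study metric, so that $\dist([v],[w])=\arccos|\langle v,w\rangle|$ for unit vectors $v,w$.

\begin{lemma}\label{l:fix}
If every element of a finite group $K$ moves $z\in\Pb(W)$ by at most $\alpha<\pi/4$, then $K$ fixes a point within $\alpha$ of $z$.
\end{lemma}

\begin{proof}
Average the orthogonal projections onto the lines $gz$, $g\in K$. The resulting operator is positive, has trace $1$, and commutes with $K$. Its largest eigenvalue is at least $\cos^2\alpha>1/2$, so it is simple. The eigenline $w$ is therefore fixed by $K$, and the eigenvalue equals $\cos^2\dist(z,w)$.
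\end{proof}

Call a finite group \emph{$M$-nilpotent} if it has a nilpotent normal subgroup of index at most $M$. A nilpotent group has an element whose order is its exponent. So an $M$-nilpotent group $\Gamma$ has exponent at most $Me(\Gamma)$.

All generating sets below are symmetric and contain $1$. We use the following form of the theorem of Breuillard, Green and Tao \cite[Remark 1.5 and Theorem 1.6]{BGT}.

\begin{theorem}[{\bf Breuillard--Green--Tao}]\label{t:bgt}
Let $T\ni1$ be a finite symmetric subset of a group, with $|T^3|\le\kappa|T|$. There are subgroups $K\lhd\Gamma_0$ such that $\Gamma_0/K$ is nilpotent, $T^2$ is covered by $O_\kappa(1)$ left cosets of $\Gamma_0$, and $T^8$ contains $K$ and a generating set of $\Gamma_0$.
\end{theorem}

We deduce a Margulis lemma that does not depend on $\dim W$. The first half of the proof follows the deduction of Gromov's theorem in \cite[\S1]{BGT}.

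\begin{lemma}\label{l:marg}
For every $D$ there is an integer $M=M(D)$ with the following property. Let $R\ge M$ be an integer and let $R^2\sigma\le1/20$. Let $\Gamma$ be a finite group acting on $W$, generated by a set $S$ of elements that move $z\in\Pb(W)$ by at most $\sigma$. Suppose that
\begin{equation}\label{e:growth}
|\Gamma|\le R^D|S^R|.
\end{equation}
Then $z$ lies within $2R^2\sigma$ of $\Pb(W')$ for some nonzero subrepresentation $W'$ on which $\Gamma$ acts through an $M$-nilpotent group.
\end{lemma}

\begin{proof}
By \eqref{e:growth}, one of the integers $r=5^iR\le R^2/5$ satisfies $|S^{5r}|\le5^{2D}|S^r|$. Apply Theorem~\ref{t:bgt} to $T=S^r$. The sets $S^i\Gamma_0$ increase strictly until they fill $\Gamma$. Hence $[\Gamma:\Gamma_0]=O_D(1)$ once $R$ is large.

The elements of $K$ and the generators of $\Gamma_0$ move $z$ by at most $\alpha=2R^2\sigma$. By Lemma~\ref{l:fix}, $K$ fixes a line $w$ within $\alpha$ of $z$. Let $W_0$ be the eigenspace of $K$ containing $w$. The group $\Gamma_0$ permutes the eigenspaces of $K$, which are mutually orthogonal, and its generators move $w$ by at most $3\alpha<\pi/2$. So $\Gamma_0$ preserves $W_0$. It acts there through a nilpotent group, since $K$ acts by scalars. The normal core of $\Gamma_0$ then acts through a nilpotent group on $W'=\sum_{g\in\Gamma}gW_0$.
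\end{proof}

\section{Areas of quotient curves}

Let $f\colon C\to\Pb(W)$ be a linear $\Gamma$-curve of degree $d$. Lengths $\ell(\cdot)$ on $C$ and $C/\Gamma$ are measured in the pulled-back metric. We write $\area$ for Riemannian area divided by $\pi$, so that
\[
\area(C/\Gamma)=d/|\Gamma|.
\]
A \emph{domain} is a quotient $\Omega=\tO/\Gamma$, where $\tO\subset C$ is an invariant compact semialgebraic subsurface on whose boundary $\Gamma$ acts freely. For $x\in C$ put $r_x(y)=\dist(f(y),\Gamma f(x))$. This is a $1$-Lipschitz function on $C/\Gamma$ whose cosine is semialgebraic. So for almost all $t$, cutting a domain along $\{r_x=t\}$ produces domains, and the coarea inequality gives
\begin{equation}\label{e:coarea}
\ell\{r_x=t\}\le\pi\,\tfrac{d}{dt}\area\{r_x\le t\}.
\end{equation}

Let $\gamma$ be an oriented based loop in $C/\Gamma$ that avoids the branch points. Lift it to a path from $y$ to $gy$; we call $g$ its \emph{monodromy}. Over this path choose unit vectors $v(s)$, $0\le s\le1$, spanning the lines given by $f$, with $\langle v',v\rangle=0$. We call $v$ a \emph{horizontal lift}; its length is $\ell(\gamma)$. Let $U_\gamma$ be the scalar multiple of $g$ with $U_\gamma v(0)=v(1)$.

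The \emph{angles} of $\gamma$ are the numbers $t\in(-\frac12,\frac12]$ such that $\exp(2\pi it)$ is an eigenvalue of $U_\gamma$. The \emph{mass} $\mu_\gamma(t)$ is the squared norm of the component of $v(0)$ in that eigenspace. Angles and masses do not depend on the lift. Reversing $\gamma$ inverts the eigenvalues and preserves their masses. If $g$ acts on $W$ with order at most $e$, then distinct angles differ by at least $1/e$.

We have $\|v(1)-v(0)\|\le\ell(\gamma)$ and
\[
|\langle v(1),v(0)\rangle-1|=\Big|\int_0^1\langle v'(s),v(0)-v(s)\rangle\,ds\Big|\le\ell(\gamma)^2/2 .
\]
Since $|\exp(2\pi it)-1|\ge4|t|$ and $\sin2\pi t=2\pi t+O(t^2)$, it follows that
\begin{equation}\label{e:mom}
\sum_t t^2\mu_\gamma(t)\le\ell(\gamma)^2/16,\qquad\Big|\sum_t t\mu_\gamma(t)\Big|\ll\ell(\gamma)^2 .
\end{equation}

\begin{lemma}\label{l:angle}
Suppose that $g$ acts on $W$ with order at most $e$, and preserves a subspace $W'$ with $\dist(f(y),\Pb(W'))\le\pi/4$. Let $t_0$ be an angle occurring on $W'$ with $|t_0|$ minimal. Then $|t_0|\ll e\,\ell(\gamma)^2$.
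\end{lemma}

\begin{proof}
At least half the mass lies on $W'$, so $t_0^2\ll\ell(\gamma)^2$. This suffices if $|t_0|\ge1/(2e)$. Otherwise every other angle $t$ has $|t|\ge1/(2e)$, and so $|t-t_0|\le2|t|\le4et^2$. Then $|t_0|\le|\sum t\mu_\gamma(t)|+4e\sum t^2\mu_\gamma(t)$, and \eqref{e:mom} applies.
\end{proof}

\begin{lemma}\label{l:iso}
Let $\Omega=\tO/\Gamma$ be a domain. Suppose that $f(\tO)$ lies within $\pi/4$ of $\Pb(W')$, where $W'$ is a subrepresentation on which $\Gamma$ acts through a group of exponent $E$.
\begin{enumerate}
\item For each boundary loop $\gamma$ choose an angle $t_\gamma$ occurring on $W'$. Then
\[
\area(\Omega)+\sum_\gamma t_\gamma\in\tfrac1E\Zb .
\]
\item If $\area(\Omega)\le1/(2E)$ and every element of $\Gamma$ acts on $W$ with order at most $e$, then $\area(\Omega)\ll e\,\ell(\partial\Omega)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in\tO$ the line $f(y)$ projects nontrivially to $W'$. So the stabilizer of $y$ acts on this line by $E$-th roots of unity. Hence $f^*\mathcal O(-E)$ descends to $\Omega$, and the holonomy of its connection around small circles at the branch points tends to $1$. Since $g^E$ is trivial on $W'$, the holonomy along $\gamma$ is $\exp(2\pi iEt_\gamma)$. By Stokes' theorem the product of these holonomies is $\exp(-2\pi iE\area(\Omega))$. This proves (1).

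In (2), $\area(\Omega)$ equals its own distance from $\frac1E\Zb$. By (1) it is at most $\sum|t_\gamma|$. Now choose the $t_\gamma$ as in Lemma~\ref{l:angle}.
\end{proof}

\begin{proposition}\label{p:local}
Let $f$ be a linear $H$-curve, let $R\ge M=M(D)$, and let $R^2\rho\le1/120$. Suppose that \eqref{e:growth} holds for all subgroups of $H$ and all their generating sets. For $x\in C$ let $\Gamma_x\le H$ be generated by the elements that move $f(x)$ by at most $6\rho$. Let $B(x,t)=\{r_x\le t\}\subset C/H$, and let
\[
\widetilde B_x=\{y\in C:\dist(f(y),\Gamma_xf(x))\le3\rho\}.
\]
\begin{enumerate}
\item $\widetilde B_x/\Gamma_x=B(x,3\rho)$.
\item $f(\widetilde B_x)$ lies within $15R^2\rho$ of $\Pb(W_x)$, for a subspace $W_x$ on which $\Gamma_x$ acts through an $M$-nilpotent group. We denote the exponent of this group by $E_x$.
\item $\area B(x,t)\gg_D t^2/e(H)$ for $0<t\le3\rho$.
\end{enumerate}
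\end{proposition}

\begin{proof}
If $y$ and $hy$ both lie in $\widetilde B_x$, then some element of $\Gamma_xh\Gamma_x$ moves $f(x)$ by at most $6\rho$, so $h\in\Gamma_x$. This gives (1), and Lemma~\ref{l:marg} gives (2).

Part (3) is the usual monotonicity argument. Put $a(s)=\area B(x,s)$, which is positive for $s>0$. Since $E_x\le Me(H)$, we may assume $a(t)\le1/(2E_x)$. Lemma~\ref{l:iso}(2) and \eqref{e:coarea} give $a(s)\ll e(H)a'(s)^2$ for almost all $s<t$. Thus $(\sqrt a)'\gg e(H)^{-1/2}$, and we integrate.
\end{proof}

The last lemma of this section is needed only for $S_m$.

\begin{lemma}\label{l:osc}
Let $\Sigma$ be a connected domain. Suppose that $\area(\Omega)\le\kappa\,\ell(\partial\Omega)^2$ for all domains $\Omega\subset\Sigma$. Then each $r_x$ varies by $O(\kappa\,\ell(\partial\Sigma))$ on $\Sigma$.
\end{lemma}

\begin{proof}
Put $\lambda=\ell(\partial\Sigma)$, and suppose that the interval $r_x(\Sigma)$ has length $\Delta>160\pi\kappa\lambda$. By the Hardy--Littlewood maximal inequality, there is a set of positive measure of $t\in r_x(\Sigma)$ for which
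\[
\ell(\partial\Sigma\cap\{|r_x-t|\le s\})\le10\lambda s/\Delta\qquad\text{for all }s>0.
\]
Interior levels separate $\Sigma$, so they have positive length. By \eqref{e:coarea} on $\Sigma$, we can therefore choose such a $t$ so that $h(s)=\area(\Sigma\cap\{|r_x-t|\le s\})^{1/2}$ satisfies $h(s)/s\to\infty$ as $s\to0$. For almost all $s$,
\[
h\le\sqrt\kappa\,(2\pi hh'+10\lambda s/\Delta).
\]
Put $\beta=1/(4\pi\sqrt\kappa)$. Wherever $h(s)\ge\beta s/2$, this inequality gives $h'(s)\ge\beta$. So if $h\ge\beta s/2$ on $(0,s_0)$, then $h(s_0)\ge\beta s_0$, and by monotonicity $h\ge\beta s/2$ on $(0,2s_0)$. Hence $h$ is unbounded, a contradiction.
\end{proof}

\section{Proofs of Theorem~\ref{t:main} and Theorem~\ref{t:exact}(2)}

\begin{proof}[Proof of Theorem~\ref{t:main}(1)]
We have $c(G)\le[G:H]c(H)$. By Proposition~\ref{p:crit}, it suffices to show that $c(H)\ll_\eps d^{1+\eps}$ for every linear $H$-curve $f$ of degree $d$.

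Let $K$ be the kernel of the action of $H$ on $f(C)$, and let $d'$ be the degree of $f(C)$. Then $d\ge|K|d'$. If $f(C)$ is rational, then $H/K\le\PGL_2(\Cb)$ has a cyclic subgroup of index at most $12$, and so $c(H)\le12d$. If $f(C)$ has geometric genus $1$, then $|H/K|\le6d'^2$, since only $d'^2$ translations preserve a line bundle of degree $d'$. In higher genus, Hurwitz's bound gives $|H/K|\le84\binom{d'-1}{2}\le42d'^2$. We may therefore assume that $|H|\le42d^2$.

Take $D=\lceil8/\eps\rceil$ and $R=\max(M(D),\lceil|H|^{1/D}\rceil)$. Then \eqref{e:growth} holds trivially. Proposition~\ref{p:local}(3), with $t=\rho=1/(120R^2)$, gives
\[
d/|H|\gg_\eps R^{-4}/e(H).
\]
Hence $c(H)\ll_\eps dR^4\ll_\eps d^{1+\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(2)]
We use generalized Fermat curves. Take primes $3\le q<p<2q$ and a primitive $q$-th root of unity $\zeta$. Let $G$ be generated by the cyclic shift of the coordinates of $\Cb^q$ and the diagonal matrices of determinant $1$ and order $p$. Then $|G|=qp^{q-1}$. Every nondiagonal element has order $q$, so $c(G)=qp^{q-2}$.

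Let $Y\subset\Pb^{q-1}$ be the line with coordinates $(u-\zeta^iw)_{i\in\Zb/q\Zb}$. Let $C$ be its preimage under the map that raises each coordinate to the $p$-th power. The functions $(u-\zeta^iw)/(u-w)$, $i\ne0$, are independent modulo $p$-th powers. So $C$ is irreducible and has degree $p^{q-1}$ over $Y$. Its degree in $\Pb^{q-1}$ is therefore $n=p^{q-2}$. The diagonal subgroup of $G$ is the Galois group of $C\to Y$, and the shift acts on $Y$ with order $q$. Thus $G$ acts faithfully on $C$, and $\nu(G)\le n<|G|$ by Proposition~\ref{p:crit}. Finally $c(G)=qn$ and $q\sim\log n/\log\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exact}(2)]
Let $G=\PSL_2(\F_p)$. We must find the largest value of $|H|/d$ over linear $H$-curves with $H\le G$. A cyclic group of order $p$ acting on a line gives the value $p$. If $p\equiv1\pmod4$, a dihedral subgroup of order $2p$ gives $2p$.

Suppose that $|H|/d>p$ with $p$ large. By Dickson's list of subgroups, $H$ is dihedral of order $p+1$ or $2p$, or a Frobenius group $\Zb/p\Zb\rtimes\Zb/q\Zb$ with $q\ge3$, or $G$ itself.

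In the dihedral case $d=1$. So $H$ has a two-dimensional representation that is projectively faithful. This forces $|H|/2$ to be odd, and for either order we get $p\equiv1\pmod4$. It remains to exclude the other two cases.

In the Frobenius case $d<q<p$, so $\Zb/p\Zb$ acts nontrivially on $f(C)$. Projecting to a suitable irreducible summand of $W$ gives a curve of degree less than $q$ that spans $\Pb^{q-1}$ and on which $H$ acts faithfully. Such a curve is rational, but $H$ does not embed in $\PGL_2(\Cb)$.

Now let $H=G$. After projecting and normalizing the image, we may assume that $W$ is irreducible and $f$ is birational onto its image. The genus of $C$ exceeds $|G|/84$. Put $j=\lceil p^{1/10}\rceil$ and $\sigma=p^{-1/25}$. Suppose that the $j$-th Veronese image of $f(C)$ spans $\Pb^{h-1}$. Castelnuovo's bound gives $|G|/84\le(jd)^2/(2h-4)$, so $|G|/h\gg p^2/j^2$.

Let $z=[v]\in f(C)$ with $\|v\|=1$. The Gram matrix of the vectors $(gv)^{\otimes j}$ has trace $|G|$ and rank at most $h$. By Cauchy--Schwarz,
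\[
\sum_{g\in G}|\langle gv,v\rangle|^{2j}\ge|G|/h\gg p^{9/5}.
\]
The elements that move $z$ by more than $\sigma$ contribute at most $|G|\exp(-j\sigma^2)=o(1)$. So there are $\gg p^{9/5}$ elements that move $z$ by at most $\sigma$.

Let $G_z$ be generated by the elements that move $z$ by at most $3\sigma$. Lemma~\ref{l:marg}, with $D=300$ and $R=\lceil p^{1/100}\rceil$, shows that $G_z\ne G$. By Dickson's list, a proper subgroup of order $\gg p^{9/5}$ contains exactly one Sylow $p$-subgroup of $G$. Let $P_z$ be the one in $G_z$. If $\dist(z,z')\le\sigma$ then $|G_z\cap G_{z'}|\gg p^{9/5}$, so $P_z=P_{z'}$. As $f(C)$ is connected, $P_z$ does not depend on $z$. But $P_{gz}=gP_zg^{-1}$, and this contradicts the simplicity of $G$.
\end{proof}

\section{Subgroups of the symmetric group}\label{s:perm}

From now on $m$ is large, $b=L(m)$ and $\tau=10^{-3}$. The \emph{diameter} of a finite group is the largest diameter of its connected Cayley graphs. We use the following results.
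\begin{enumerate}
\item[(F1)] A subgroup of $S_n$ has diameter at most $\exp((1+o(1))\sqrt{n\log n})$ \cite{BS}.
\item[(F2)] $A_n$ has diameter at most $\exp((\log n)^{O(1)})$ \cite{HS}.
\item[(F3)] A product of $r$ nonabelian simple groups, each of diameter at most $\Delta$, has diameter $O(r^3\Delta^2)$ (\cite[Lemma 5.4]{BS}; see also \cite{Do}).
\item[(F4)] A primitive group of degree $n$ has a normal subgroup of index $n^{O(\log n)}$ that is trivial or a power of an alternating group of degree at most $n$ \cite{Ca,Ma}.
\item[(F5)] (Jordan) A primitive group of degree $n$ that contains a cycle of prime length $p$ is $(n-p+1)$-transitive, and contains $A_n$ if $n\ge p+3$ \cite[\S13]{Wi}.
\end{enumerate}

Call a prime \emph{large} if it exceeds $\sqrt m$ and is not a Mersenne prime. Let $w(N)$ be the sum of the large primes dividing $N$. Suppose that $N$ is the order of an element of $S_m$. The other primes contribute a factor $\exp(O(\sqrt m))=b^{o(1)}$ to $N$, and the large primes contribute at most $L(w(N))$. So by \eqref{e:landau}, for fixed $\alpha>0$,
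\begin{equation}\label{e:w}
N\ge b^{\alpha-o(1)}\quad\Longrightarrow\quad w(N)\ge(\alpha^2-o(1))m .
\end{equation}

\begin{lemma}\label{l:growth}
For every $\delta>0$ there is a $D$ such that, for large $m$, inequality \eqref{e:growth} holds with $R=\lfloor b^\delta\rfloor$ for every $\Gamma\le S_m$ and every generating set $S$.
\end{lemma}

\begin{proof}
\emph{Step 1: a series with short generators.} Call a direct product of nonabelian simple groups \emph{semisimple}. Let $\theta(\Gamma)$ be the least normal subgroup of $[\Gamma,\Gamma]$ with semisimple quotient. The \emph{height} of $\Gamma$ is the least $t$ with $\theta^t(\Gamma)=1$; it is at most $\log_2|\Gamma|$. The operation $\theta$ commutes with surjections and preserves inclusions of normal subgroups. So height is subadditive in extensions, and the height of a subdirect product is the largest height of a factor.

By (F4), primitive groups of degree at most $m$ have height $O(\log^2m)$. Pass to orbits and maximal blocks, which at least halves the degree each time. This shows that $\Gamma$ has height $O(\log^3m)$, and that its nonabelian composition factors are alternating of degree at most $m$ or have order $m^{O(\log m)}$. By (F2) and (F3), the semisimple factors of the series
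\[
\Gamma\ge[\Gamma,\Gamma]\ge\theta(\Gamma)\ge[\theta(\Gamma),\theta(\Gamma)]\ge\cdots
\]
have diameter $\exp((\log m)^{O(1)})$.

By Schreier's lemma, the kernel of a map onto a group of diameter $\Delta$ is generated by words of length at most $2\Delta+1$. A derived subgroup is generated by words of length $O(m^2)$. Indeed, conjugate the commutators of the generators by words of increasing length; the subgroups so generated stabilize within $\log_2m!\le m^2$ steps.

Now refine the abelian factors of the series, adding one generator at a time. We obtain a number $Q=\exp((\log m)^{O(1)})$ and a subnormal series of length at most $m^2$. Each factor is either semisimple and covered by elements of $S^Q$, or cyclic and generated by an element of $S^Q$. Let $n_i\le b$ be the orders of the cyclic factors. Multiply coset representatives along the series, omitting the cyclic factors with $n_i>b^{\delta/2}$. The products are distinct and have length at most $m^2Qb^{\delta/2}\le R$. Hence $|\Gamma|\le b^I|S^R|$, where $I$ is the number of omitted factors.

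\emph{Step 2: $I$ is bounded.} Every finite group has a solvable subgroup whose order is divisible by the product of the orders of its abelian composition factors. To see this, take a minimal normal subgroup $N$ and apply induction to the quotient. Take the preimage of the resulting subgroup. If $N$ is nonabelian, replace the preimage by a minimal supplement to $N$; this meets $N$ inside its own Frattini subgroup, so it is solvable.

Let $P$ be a Hall subgroup, for the set of large primes, of such a solvable subgroup of $\Gamma$. Its nontrivial orbits have prime lengths $p_j$, and $\sum p_j\le m$. A solvable transitive group of prime degree is affine, so $|P|$ divides $\prod p_j(p_j-1)$. Therefore $\sum_iw(n_i)\le2m$. By \eqref{e:w} we get $I\le9/\delta^2$, and $D=\lceil10/\delta^3\rceil$ works.
\end{proof}

\begin{lemma}\label{l:exp}
Fix $M$. For large $m$, every $M$-nilpotent quotient of a subgroup $\Gamma\le S_m$ has exponent at most $b$.
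\end{lemma}

\begin{proof}
Replace $\Gamma$ by a minimal subgroup that maps onto the quotient. The kernel then lies in the Frattini subgroup. So the preimage $N$ of the nilpotent normal subgroup is nilpotent, and $[\Gamma:N]\le M$. Let $E=\prod p^{a_p}$ be the exponent of $\Gamma$, and let $\Pi=\{p:p^{a_p}\ge2M^2\}$.

Assign to each $p\in\Pi$ an orbit $O$ of $\Gamma$ on which some $p$-element has a cycle of length $p^{a_p}$. The Sylow $p$-subgroup of $N$ is normal in $\Gamma$. So its orbits in $O$ have a common length $n_p\ge p^{a_p}/M\ge2M$, which divides $|O|$. If two or more primes are assigned to $O$, then
\[
|O|\ge\prod n_p\ge M\sum n_p\ge\sum p^{a_p},
\]
where $p$ runs over those primes. The inequality $|O|\ge\sum p^{a_p}$ is clear for a single prime. Hence $\sum_{p\in\Pi}p^{a_p}\le m$.

If $\Pi$ contains every prime divisor of $E$, this gives $E\le b$. Otherwise choose $p\mid E$ outside $\Pi$. Then $pE$ is the order of a permutation of $m+O_M(1)$ letters. So $2E\le(1+o(1))b$ by \eqref{e:landau}.
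\end{proof}

\begin{lemma}\label{l:cyc}
Fix $M$ and let $m$ be large. Suppose that $\Gamma\le S_m$ has an $M$-nilpotent quotient of exponent at least $b^{1-\tau}$. Then $\Gamma$ has a normal subgroup $\Gamma_1$ of index at most $M$ with the following property. For every $g\in\Gamma$ of order at least $b^{1-\tau}$ we have $\Gamma_1=A_g\times P_g$, where $A_g\le\langle g\rangle$ and $P_g$ moves at most $12\tau m$ letters.
\end{lemma}

\begin{proof}
Choose $g_0\in\Gamma$ whose image has order at least $b^{1-\tau}/M$. By \eqref{e:w}, the large primes dividing this order have sum at least $(1-2\tau)m$. The corresponding $p$-parts $c_p$ of $g_0$ have disjoint supports. So the primes for which $c_p$ is a single $p$-cycle have sum at least $(1-4\tau)m$.

For such a prime let $N_p$ be the normal closure of $c_p$ in $\Gamma$. As $p>M$, its image in the quotient is a $p$-group. Also $N_p$ is a direct product, over its nontrivial orbits, of transitive groups $T$ generated by conjugates of $c_p$. Each $T$ is primitive, since a $p$-cycle fixes every block of a nontrivial block system. It has a quotient of order $p$, so it is not alternating or symmetric. By (F5) its degree $n$ is at most $p+2$.

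It follows that $T$ has a normal subgroup of index $p$ and order prime to $p$. Consider the pointwise stabilizer in $T$ of the $n-p$ letters outside a $p$-cycle. It is transitive of degree $p$, so it meets that normal subgroup trivially, and has order $p$. If $n>p$, then by (F5) either $T$ or a point stabilizer is sharply $2$-transitive of degree $p+1$. This makes $p+1$ a prime power and $p$ a Mersenne prime, which we have excluded. Thus $|T|=p$, and $N_p$ is a $p$-group.

The groups $N_p$ commute with each other, so their supports are disjoint. The primes with $N_p=\langle c_p\rangle$ therefore have sum at least $(1-8\tau)m$. Let $A$ be the product of these $N_p$, and let $\Gamma_1$ be its centralizer in $\Gamma$. The group $A$ injects into the nilpotent normal subgroup of the quotient. Its image is central there, being a product of normal subgroups of prime order. Hence $[\Gamma:\Gamma_1]\le M$. Moreover $\Gamma_1$ lies in the product of $A$ with the symmetric group of the remaining letters.

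Let $g$ have order at least $b^{1-\tau}$. As in the first paragraph, its $p$-parts that are cycles of large prime length cover at least $(1-4\tau)m$ letters. They lie in $\Gamma_1$, since $p>M$. So each of them belongs to $A$ or has support disjoint from that of $A$. Those in $A$ cover at least $(1-12\tau)m$ letters. Let $A_g$ be the group they generate, and let $P_g$ be the subgroup of $\Gamma_1$ fixing these letters.
\end{proof}

Since $\sqrt{12\tau}<1/9$, it follows from \eqref{e:landau} and (F1) that
\begin{equation}\label{e:P}
\text{every subgroup }P\le P_g\text{ has }e(P)\le b^{1/9}\text{ and diameter at most }b^{1/9}.
\end{equation}

\section{Finishing the proof of Theorem~\ref{t:exact}}

The upper bounds in Theorem~\ref{t:exact}(1) follow from Example~\ref{ex:cyc} and the inclusion $S_{m-2}\le A_m$. By Proposition~\ref{p:crit}, the lower bounds follow if there is no linear $H$-curve with $H\le S_m$ and
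\begin{equation}\label{e:contra}
\area(C/H)<1/b .
\end{equation}
Assume that there is one. Put
\[
\rho=b^{-\tau/10},\qquad R=\lfloor\rho^{-1/8}\rfloor,\qquad\ell_0=\frac{10}{b\rho},\qquad\Lambda=\frac1{b\rho^4}.
\]
By Lemma~\ref{l:growth}, Proposition~\ref{p:local} applies with absolute constants $D$ and $M$. Thus $f(\widetilde B_x)$ lies within $15\rho^{3/4}$ of $\Pb(W_x)$, and $E_x\le b$ by Lemma~\ref{l:exp}.

Fix a base point on each loop in $C/H$. We call a loop
\begin{itemize}
\item \emph{short} if its length is at most $\ell_0$;
\item \emph{winding} if its monodromy has order at least $b^{1-\tau}$;
\item \emph{clear} if the mass of one angle, denoted $t_\gamma$, exceeds the mass of each other angle by at least $\rho^{10}$.
\end{itemize}
Let $\gamma$ be short. By \eqref{e:mom}, three quarters of its mass lies on $|t|\le\ell_0/2$, where there are at most $11/\rho$ angles. So some angle has mass at least $\rho/15$. Moreover, if $\gamma\subset B(x,3\rho)$ is lifted to $\widetilde B_x$, then
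\begin{equation}\label{e:heavy}
\mu_\gamma(t)\ge\rho/20\quad\Longrightarrow\quad|t|\ll\rho^{-1/2}\ell(\gamma)=o(b^{\tau-1}),\text{ and }t\text{ occurs on }W_x .
\end{equation}
The second conclusion holds because $W_x^\perp$ carries mass $O(\rho^{3/2})$.

A \emph{patch} is a connected domain $\Omega$ contained in some $B(x,3\rho)$, with $\ell(\partial\Omega)\le\Lambda$. We will cut $C/H$ into patches along clear loops, and use the angles $t_\gamma$ to round the area of each patch to a multiple of $1/E_x$. The main point is that the rounded area is never negative. To prove this, we first show that the significant masses on all winding loops of a patch come from one family of eigenvectors.

\begin{lemma}\label{l:frame}
Let $\Omega\subset B(x,3\rho)$ be a patch that contains a winding loop, and suppose that $E_x\ge b^{1-\tau}$. Let $\tO$ be a component of its preimage in $\widetilde B_x$, with stabilizer $\Gamma$. There are a normal subgroup $N\le\Gamma$ of index at most $M$, a set $\Psi$ of $O(1/\rho)$ linear characters of $N$, and unit eigenvectors $w_\chi\in W$ for $\chi\in\Psi$, with the following properties. Write $s_\chi=\langle v,w_\chi\rangle$, where $v$ is a unit vector spanning $f(y)$ and $y\in\tO$.
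\begin{enumerate}
\item $|s_\chi|^2\gg\rho$ on $\tO$.
\item Let $\gamma\subset\Omega$ be a short winding loop, lifted from any $y\in\tO$ over its base point. Let $j$ be the order of its monodromy modulo $N$. There is an injection $\chi\mapsto t(\chi)$ from $\Psi$ to the angles of $\gamma$, whose image contains all angles of mass at least $\rho/20$, such that
\[
\mu_\gamma(t(\chi))=|s_\chi(y)|^2+O(b^{-3/4}),\qquad U_\gamma^jw_\chi=\exp(2\pi ijt(\chi))\,w_\chi .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:cyc} to $\Gamma_x$ and put $N=\Gamma\cap\Gamma_1$. Fix $y_0\in\tO$ and a unit vector $v_0$ spanning $f(y_0)$. Let $\Psi$ consist of the linear characters $\chi$ of $N$ for which the $\chi$-component of $v_0$ has squared norm at least $\rho/40$. Let $w_\chi$ be that component, normalized.

Let $g\in\Gamma$ be any element of order at least $b^{1-\tau}$. Then $N=A\times P$, with $A=A_g$ and $P=P_g\cap\Gamma$. For a character $\psi$ of $A$, let $\pi_\psi$ be the projection onto its eigenspace $W_\psi$. The function $\|\pi_\psi v\|$ on $\Pb(W)$ is $1$-Lipschitz and $\Gamma_1$-invariant. The connected set $f(\tO)$ lies within $3\rho$ of a union of at most $M$ orbits of $\Gamma_1$. Hence $\|\pi_\psi v\|$ varies by $O(\rho)$ on $\tO$.

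Suppose that $\|\pi_\psi v_0\|^2\ge\rho/40$, and let $F\colon C\to\Pb(W_\psi)$ be the projection of $f$. We claim that $F(\tO)$ lies within $b^{-3/4}$ of a point fixed by $N$. This is clear if $F$ is constant. Otherwise let $N$ act on $W_\psi$ through $P$. This does not change the projective action, and makes $F$ a linear $N$-curve.

On $\tO$ we have $|dF|\ll\rho^{-1/2}|df|$. So in the metric given by $F$, the domain $\tO/N$ has area $O(1/(b\rho))$ and boundary length $O(\rho^{-1/2}\Lambda)$. Also $F(\tO)$ lies within $O(\rho^{1/4})$ of $\Pb(W_x\cap W_\psi)$. By \eqref{e:P}, $P$ acts on this subspace with exponent at most $Mb^{1/9}$. Thus Lemma~\ref{l:iso}(2) applies to all subdomains, with $e=b^{1/9}$. By Lemma~\ref{l:osc}, $F(\tO)$ lies within
\[
O(b^{1/9}\rho^{-1/2}\Lambda)\le b^{-7/8}
\]
of the orbit $PF(y_0)$. Since $F(\tO)$ is connected and contains this orbit, $P$ is generated by the elements that move $F(y_0)$ by at most $2b^{-7/8}$. By \eqref{e:P}, every element of $P$ moves $F(y_0)$ by at most $2b^{1/9-7/8}=o(b^{-3/4})$. Lemma~\ref{l:fix} now proves the claim.

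By the claim, a character $\chi\in\Psi$ is the character of the fixed line attached to $\psi=\chi|_A$, and
\[
\pi_\psi v=s_\chi w_\chi+O(b^{-3/4})\qquad\text{on }\tO .
\]
This proves (1), and shows that restriction to $A$ is injective on $\Psi$. The claim also shows that every $\psi$ with $\|\pi_\psi v\|^2\ge\rho/20$ somewhere on $\tO$ is the restriction of a member of $\Psi$.

For (2), take $g$ to be the monodromy of $\gamma$. Since $A\le\langle g\rangle$, each eigenspace of $U_\gamma$ lies in a single $W_\psi$. Distinct angles on the same $W_\psi$ differ by at least $1/[\langle g\rangle:A]\ge1/(Mb^{1/9})$. Let $t(\chi)$ be the angle on $W_{\chi|_A}$ nearest to $0$. By \eqref{e:mom}, the others have total mass $O(b^{2/9}\ell_0^2)\le1/b$. This gives the assertions about masses. It also shows that $w_\chi$ has a nonzero component in the eigenspace of $t(\chi)$. As $w_\chi$ is an eigenvector of $U_\gamma^j$, the last formula follows.
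\end{proof}

In the setting of Lemma~\ref{l:frame} put $\Sigma=\tO/N$, a cover of $\Omega$ of degree $[\Gamma:N]\le M$. Each $|s_\chi|$ is a function on $\Sigma$, and
\begin{equation}\label{e:grad}
\big|\nabla\log|s_\chi|\big|\ll\rho^{-1/2}.
\end{equation}

\begin{lemma}\label{l:clear}
For each $x$, the set of $t\in(\rho,2\rho)$ such that $\{r_x=t\}$ contains a short loop that is not clear has outer measure $O(\rho^{5/4})$.
\end{lemma}

\begin{proof}
By \eqref{e:coarea} and \eqref{e:contra}, some ball $B(x,t^*)$ with $2\rho<t^*<3\rho$ is a domain with boundary length at most $\ell_0$. Its components are patches.

Let $\gamma$ be a short loop in such a component $\Omega$, and suppose that it is not clear. It has two angles whose masses are at least $\rho/20$ and differ by less than $\rho^{10}$. By \eqref{e:heavy}, its monodromy has order at least $b^{1-\tau}$ on $W_x$. So Lemma~\ref{l:frame} applies to $\Omega$, and the two angles are $t(\chi)$ and $t(\chi')$ with $\chi\ne\chi'$.

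The function $u=\log|s_\chi/s_{\chi'}|$ is harmonic on $\Sigma$. Let $\hat\gamma\subset\Sigma$ be the closed lift of $\gamma$, of degree $j$. By Lemma~\ref{l:frame}(2) and \eqref{e:grad}, $|u|<\rho^8$ on $\hat\gamma$. Along $\hat\gamma$, the holomorphic function $s_\chi/s_{\chi'}$ is multiplied by $\exp(2\pi ij(t(\chi)-t(\chi')))$, a nontrivial root of unity of order at most $b$. By the Cauchy--Riemann equations,
\[
\int_{\hat\gamma}|\nabla u|\ge2\pi/b .
\]
On the other hand, apply Green's formula to $u$ and its truncation at $\pm\rho^8$. By \eqref{e:grad},
\[
\int_{\{|u|<\rho^8\}}|\nabla u|^2\ll\rho^{15/2}\ell(\partial\Omega).
\]
By the coarea and Cauchy--Schwarz inequalities, the levels $t$ arising from a given triple $(\Omega,\chi,\chi')$ have outer measure
\[
\ll b\int_{\{|u|<\rho^8\}}|\nabla u|\ll b\,\big(\rho^{15/2}\area(\Omega)\,\ell(\partial\Omega)\big)^{1/2}.
\]
Sum over the $O(\rho^{-2})$ pairs of characters, and then over $\Omega$ using Cauchy--Schwarz. The total is $\ll b\rho^{-2}(\rho^{15/2}\ell_0/b)^{1/2}\ll\rho^{5/4}$.
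\end{proof}

\begin{lemma}\label{l:pos}
Let $\Omega\subset B(x,3\rho)$ be a patch whose boundary loops are short and clear. Then
\[
a(\Omega):=\area(\Omega)+\sum_{\gamma\subset\partial\Omega}t_\gamma
\]
is either $0$ or at least $1/b$.
\end{lemma}

\begin{proof}
By \eqref{e:heavy} and Lemma~\ref{l:iso}(1), $a(\Omega)\in\frac1{E_x}\Zb$. Since $E_x\le b$, it suffices to show that $a(\Omega)>-1/E_x$.

By \eqref{e:heavy}, $\sum|t_\gamma|\ll\rho^{-1/2}\Lambda=o(b^{\tau-1})$. This settles the case $E_x<b^{1-\tau}$.

If $\gamma$ is not winding, its angles are at least $b^{\tau-1}$ apart, so $t_\gamma$ is the angle nearest to $0$. If no boundary loop is winding, Lemma~\ref{l:angle} therefore gives $\sum|t_\gamma|\ll b^{1-\tau}\ell_0\Lambda=o(1/b)$. This settles a second case.

In the remaining case Lemma~\ref{l:frame} applies, and $\Psi$ is nonempty. Put $q=\rho^{-11}$, and on $\Sigma$ define
\[
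u=\frac1q\log\sum_{\chi\in\Psi}|s_\chi|^q,\qquad p_\chi=\frac{|s_\chi|^q}{\sum_{\chi'}|s_{\chi'}|^q}.
\]
If $\tilde f$ is a local holomorphic lift of $f$ to $W\setminus\{0\}$, then $u+\log\|\tilde f\|$ is subharmonic. Hence
\begin{equation}\label{e:sub}
\area(\Sigma)+\frac1{2\pi}\int_{\partial\Sigma}\partial_nu\ge0,\qquad\text{where}\quad\partial_nu=\sum_\chi p_\chi\,\partial_n\log|s_\chi|
\end{equation}
and $\partial_n$ is the outward normal derivative.

Let $\hat\gamma$ be a boundary loop of $\Sigma$, covering $\gamma$ with degree $j$. Put
\[
\phi_\chi=\frac1{2\pi}\int_{\hat\gamma}\partial_n\log|s_\chi|=O(\rho^{-1/2}\ell(\gamma)).
\]
By the Cauchy--Riemann equations, $2\pi\phi_\chi$ is the change of $\arg s_\chi$ along a horizontal lift of $\hat\gamma$. Therefore $U_\gamma^jw_\chi=\exp(2\pi i\phi_\chi)w_\chi$. There are two possibilities.
\begin{itemize}
\item If $\gamma$ is not winding, then $\phi_\chi$ and $jt_\gamma$ are angles of $U_\gamma^j$ of size $o(b^{\tau-1})$. So $\phi_\chi=jt_\gamma$ for every $\chi$.
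\item If $\gamma$ is winding, then $t_\gamma=t(\chi_0)$ for some $\chi_0$, and $\phi_{\chi_0}=jt_\gamma$. Since $\gamma$ is clear, at the base point we have $|s_\chi/s_{\chi_0}|^2\le1-\rho^{10}/2$ for all $\chi\ne\chi_0$. So $p_\chi\le\exp(-1/(4\rho))$ there.
\end{itemize}
By \eqref{e:grad}, each $p_\chi$ varies along $\hat\gamma$ by a factor $1+O(q\rho^{-1/2}\ell_0)$. In both cases we obtain
\[
\frac1{2\pi}\int_{\hat\gamma}\partial_nu=jt_\gamma+O(b^{-1/2}\ell(\gamma)).
\]
The degrees $j$ of the loops over a given $\gamma$ add up to $[\Gamma:N]$. So \eqref{e:sub} gives
\[
[\Gamma:N]\,a(\Omega)\ge-O(b^{-1/2}\Lambda)=-o(1/b).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exact}(1)]
Choose a maximal family of points $x_1,\dots,x_J$ with $r_{x_i}(x_{i'})>\rho$ for $i\ne i'$. The balls $B(x_i,\rho)$ cover $C/H$, and the balls $B(x_i,\rho/2)$ are disjoint. By Proposition~\ref{p:local}(3) and \eqref{e:contra}, $J\ll\rho^{-2}$.

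Choose radii $t_i\in(\rho,2\rho)$ one after another, so that the level $\{r_{x_i}=t_i\}$ has length at most $\ell_0$, consists of clear loops, and misses the earlier levels. The first condition excludes a set of radii of measure at most $\rho/3$, by \eqref{e:coarea}. The second excludes measure $o(\rho)$, by Lemma~\ref{l:clear}. The third excludes measure at most $J\ell_0=o(\rho)$, because $r_{x_i}$ is $1$-Lipschitz. So the choice is possible.

These levels have total length at most $J\ell_0\le\Lambda$. They cut $C/H$ into connected domains, each contained in some $B(x_i,t_i)$. Each of these is a patch to which Lemma~\ref{l:pos} applies. Every loop occurs as a boundary twice, with opposite orientations, so its two contributions $t_\gamma$ cancel. Hence
\[
\area(C/H)=\sum_\Omega a(\Omega).
\]
The left side is positive, and each term on the right is $0$ or at least $1/b$. This contradicts \eqref{e:contra}.
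\end{proof}

\begin{thebibliography}{BGT}

\bibitem[BS]{BS} L. Babai and \'A. Seress, \emph{On the diameter of permutation groups}, European J. Combin. 13 (1992), 231--243.

\bibitem[BGT]{BGT} E. Breuillard, B. Green and T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012), 115--221.

\bibitem[BR]{BR} J. Buhler and Z. Reichstein, \emph{On the essential dimension of a finite group}, Compositio Math. 106 (1997), 159--179.

\bibitem[Ca]{Ca} P. J. Cameron, \emph{Finite permutation groups and finite simple groups}, Bull. London Math. Soc. 13 (1981), 1--22.

\bibitem[Do]{Do} D. Dona, \emph{The diameter of products of finite simple groups}, arXiv:1902.06932.

\bibitem[DR]{DR} A. Duncan and Z. Reichstein, \emph{Versality of algebraic group actions and rational points on twisted varieties}, J. Algebraic Geom. 24 (2015), 499--530.

\bibitem[FW]{FW} B. Farb and J. Wolfson, \emph{Essential dimension relative to branched covers of degree at most $n$}, arXiv:2510.22786.

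\bibitem[HS]{HS} H. A. Helfgott and \'A. Seress, \emph{On the diameter of permutation groups}, Ann. of Math. 179 (2014), 611--658.

\bibitem[Ma]{Ma} A. Mar\'oti, \emph{On the orders of primitive groups}, J. Algebra 258 (2002), 631--640.

\bibitem[Ni]{Ni} J.-L. Nicolas, \emph{On Landau's function $g(n)$}, in: The Mathematics of Paul Erd\H{o}s I, Springer; arXiv:1312.2569.

\bibitem[Sh]{Sh} A. Shukla, \emph{The finite-degree profile of essential dimension I: general theory and characteristic prime to $|G|$}, arXiv:2610.07508.

\bibitem[Wi]{Wi} H. Wielandt, \emph{Finite Permutation Groups}, Academic Press, 1964.

\end{thebibliography}

\end{document}
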